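\documentclass[letterpaper,reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\epsilon{\varepsilon}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathfrak{a}}
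\newcommand{\bb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\dlog}{dlog}

\title{Boundedness of log Fano varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the BAB conjecture in every dimension over algebraically closed fields of large characteristic.
More precisely, the $n$-dimensional $\epsilon$-lc weak log Fano varieties of characteristic $p>p_0(n,\epsilon)$ belong to one family of finite type over $\Z$.
We assume nothing about the Gorenstein index, complements or cohomology, and we use neither resolution of singularities nor the minimal model program in positive characteristic.
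Along the way we show, in characteristic zero, that a graded linear series which is asymptotically $\epsilon$-lc with respect to a top form is klt at a finite level.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a \emph{weak Fano variety} we mean a projective klt variety whose anti-canonical divisor is nef and big.
These varieties are unbounded already in dimension two.
They are expected to become bounded once their log discrepancies are kept away from zero.

\begin{conj}[BAB conjecture]\label{BAB}
Let $k$ be an algebraically closed field, $n$ a positive integer and $\epsilon>0$.
The projective $n$-folds $X$ over $k$ which carry an $\epsilon$-lc pair $(X,B)$ with $-(K_X+B)$ nef and big form a bounded family.
\end{conj}

The toric case is due to A.~and L.~Borisov \cite{BB}, the case of surfaces to Alexeev \cite{Ale}, and the case of characteristic zero to Birkar \cite{Bir1,Bir2}.
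For surfaces the bounds do not depend on the characteristic \cite{CTW}.

For threefolds of characteristic $p>5$, partial results were obtained by Zhuang \cite{Zhu} and Das \cite{Das}.
Sato \cite[Theorem A]{Sat} then bounded weak Fano threefolds under three kinds of hypotheses: a fixed Gorenstein index, an $\epsilon$-lc complement with coefficients in a DCC set, and vanishing conditions of Kodaira type.
Recently Liu \cite{Liu} and Jiang \cite[Theorem 1.2]{Jia} proved Conjecture \ref{BAB} for threefolds of characteristic larger than an absolute constant.
These works rely on resolution of singularities and the minimal model program for threefolds.
Neither tool is available in higher dimension.
Our main result has no restriction on the dimension.

\begin{thmA}[Theorem \ref{main}]\label{A}
For every integer $n\ge 1$ and every $\epsilon>0$ there are integers $p_0=p_0(n,\epsilon)$ and $v=v(n,\epsilon)$ with the following property.
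Let $X$ be a normal projective $n$-fold over an algebraically closed field $k$ of characteristic $p>p_0$, and let $B$ be an effective $\R$-divisor such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(X,B)$ is $\epsilon$-lc, and
\item $-(K_X+B)$ is nef and $-K_X$ is big.
\end{enumerate}
Then $X$ has a very ample divisor $H$ with $(H^n)\le v$.
Moreover, $X$ lifts to the ring of Witt vectors of $k$, admits a projective resolution, has rational singularities, and satisfies $H^l(X,\sO_X)=0$ for $l>0$.
\end{thmA}

Condition (ii) holds when $-(K_X+B)$ is nef and big, so Conjecture \ref{BAB} is true for $p>p_0(n,\epsilon)$.
In the setting of \cite[Theorem A]{Sat} we obtain the following statement.
It has no cohomological hypothesis and no condition on the singularities of the complement.

\begin{thmA}[Corollary \ref{index}]\label{B}
Fix integers $n,r\ge1$, a real number $\delta>0$ and an algebraically closed field $k$ of characteristic $p>p_0(n,1/r)$.
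Consider the pairs $(X,\Delta)$ over $k$ such that $X$ is a weak Fano $n$-fold, $rK_X$ is Cartier, $K_X+\Delta\sim_\Q0$, and the non-zero coefficients of $\Delta$ are at least $\delta$.
These pairs form a bounded family.
\end{thmA}

\begin{rem}
The number $p_0$ is not explicit and depends on $\epsilon$.
We prove nothing for $p\le p_0$.
In particular we do not recover \cite[Theorem A]{Sat} for the finitely many primes $5<p\le p_0$, and for $n=3$ the threshold in \cite{Jia} is independent of $\epsilon$.
The boundedness in Theorem \ref{A} is new for $n\ge4$.
\end{rem}

We now outline the proof.
Take a sequence of varieties $X_i$ as in Theorem \ref{A}, with characteristics tending to infinity.
If they were birationally bounded, an ultraproduct would give a limit in characteristic zero, as in \cite{dFM}.
We do not know this at the outset.
Instead we show in Section \ref{sec4} that the cone over $X_i$ defined by $-K_{X_i}$ has a rational fibration with two properties: its generic fiber is birationally bounded, and the polarization is very large in all directions of the base.
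Fibrations of this kind are familiar from the theory of Seshadri constants in characteristic zero \cite{EKL,HwK,AI}.
We replace the differentiation used there by the $q$-th roots which define test ideals (cf.~\cite{BMS,Mus}).

The generic fibers do have a limit in characteristic zero.
It carries a top form and a graded linear series, which is not known to be finitely generated.
The $\epsilon$-lc condition enters through the next theorem, whose notation is explained in Subsection \ref{notation}.

\begin{thmA}[Theorem \ref{finite level}]\label{C}
Let $W$ be a smooth projective geometrically connected variety over a field of characteristic zero, $\eta\ne0$ a rational top form, and $\gamma>0$ a rational number.
Let $0\ne V_e\subseteq H^0(W,eH)$, $e\ge1$, be a graded linear series.
Assume that for some $\epsilon>0$ we have
\[
\sup_e\Big(A_\eta(E)-\frac{\gamma}{e}\ord_E(V_e)\Big)\ge\epsilon
\]
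for every divisor $E$ over $W$.
Then for every sufficiently divisible $e$ we have $A_\eta(E)>\frac{\gamma}{e}\ord_E(V_e)$ for all $E$.
\end{thmA}

This is closely related to the conjecture of Jonsson and Musta\c{t}\u{a} \cite{JM} that asymptotic jumping numbers are computed by quasi-monomial valuations.
Xu \cite{Xu} proved that conjecture for log canonical thresholds, using boundedness of complements.
We need arbitrary jumping numbers, and we argue with Kawamata--Viehweg vanishing instead.
The plan of making a divisor toroidal on a bounded model comes from \cite{Bir2} and \cite{Xu}.

In Section \ref{sec5} we combine Theorem \ref{C} with Hara's surjectivity theorem \cite{Har} to extend functions from the generic fiber to the cone.
If the base had positive dimension, this would produce a non-constant function of degree zero.
Hence the cones are birationally bounded, and the $X_i$ have klt complements of bounded index.
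In Section \ref{sec6} we conclude along the lines of \cite{HX} and \cite[Section 7]{Sat}, by applying \cite{BCHM} to the limit.
The results of \cite{Bir1,Bir2} are not used.

\section{Preliminaries}

\subsection{Notation and conventions}\label{notation}

We write $\N=\Z_{\ge0}$ and $\one=(1,\dots,1)$.
Let $L/K$ be a finitely generated regular field extension.
\begin{enumerate}
\item A \emph{model} of $L/K$ is a normal $K$-variety with function field $L$.
A \emph{divisor over} a model is a prime divisor $E$ on some model.
A \emph{divisorial valuation} is a positive rational multiple of some $\ord_E$.
Log discrepancies are extended to divisorial valuations by homogeneity.

\item We write $A_{X,B}(E)$ for the log discrepancy, and $A_X(E)$ if $B=0$.
A pair is \emph{$\epsilon$-lc} if $K_X+B$ is $\R$-Cartier and $A_{X,B}(E)\ge\epsilon$ for all $E$ over $X$.
An \emph{lc place} is a divisor with log discrepancy zero.
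We say \emph{sub-lc} when $B$ need not be effective.

\item Let $\xi\neq0$ be a rational $j$-canonical form and $E$ a prime divisor on a smooth model.
We set $A_\xi(E)=1+\ord_E(\xi)/j$.
A \emph{top form} is a rational $1$-canonical form.
For a top form $\eta$ and a smooth proper model $W$ we have $A_\eta(w)=A_W(w)+w(\Div\eta)$.

\item For a non-zero finite-dimensional subspace $V\subseteq L$, we set $w(V)=\min_{f\in V}w(f)$.
We say that $V$ is \emph{free on $W$ with divisor $M$} if $V\cdot\sO_W=\sO_W(M)$ for a Cartier divisor $M$.
Then $w(V)=-w(M)$.
A \emph{graded linear series} is a sequence of subspaces $V_e\subseteq H^0(W,eH)\subseteq L$ with $V_eV_{e'}\subseteq V_{e+e'}$.

\item Let $W$ be smooth and projective of dimension $d$, let $H$ be very ample and let $G$ be effective.
The multiplicities of $G$ are at most its degree, so
\begin{equation}\label{izumi}
w(G)\le (H^{d-1}\cdot G)\,A_W(w).
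\end{equation}
\end{enumerate}

\begin{lem}\label{round}
Let $W$ be a smooth proper model and $P$ a $\Q$-divisor with SNC support.
A top form $\xi\ne0$ lies in $H^0(W,\omega_W(\lceil P\rceil))$ if and only if $A_\xi(w)+w(P)>0$ for all divisorial valuations $w$.
\end{lem}

\begin{proof}
For the prime divisors of $W$ the inequality says $\Div\xi+\lceil P\rceil\ge0$.
If this holds, then $A_\xi(w)+w(P)\ge A_W(w)-w(\lceil P\rceil-P)>0$ for all $w$.
\end{proof}

\subsection{Spreading out}\label{spread}

We fix a non-principal ultrafilter on $\N$.
A property holds for \emph{almost all} $i$ if it holds on a member of the ultrafilter.
Let $K_i$ be fields of characteristic $p_i\to\infty$.
Their ultraproduct $K$ is a field of characteristic zero, and it is algebraically closed if the $K_i$ are.

A finite collection of varieties, morphisms, divisors, functions and forms over $K$ is defined over a finitely generated subring $S\subseteq K$.
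The inclusion of $S$ is induced by homomorphisms $S\to K_i$, defined for almost all $i$.
Base change gives objects over $K_i$, which we call \emph{specializations} and mark with the subscript $i$.
We may always localize $S$.
So the following are preserved for almost all $i$: smoothness, geometric integrality and normality, the SNC condition, ampleness, birationality, orders of given functions and forms along given divisors, and dimensions of given cohomology groups.

Conversely, there are two situations in which a sequence of objects over $K_i$ is the specialization of an object over $K$, called its \emph{limit}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\mathcal F$ is a coherent sheaf on a projective $K$-variety $W$, then $H^0(W,\mathcal F)$ is the ultraproduct of the spaces $H^0(W_i,\mathcal F_i)$.
Hence sequences of sections, or of subspaces, have limits.
\item Geometrically integral subvarieties of $\PP^r_{K_i}$ of bounded degree have finitely many Hilbert polynomials \cite[Corollaire 6.11]{Kle}.
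They are points of a scheme of finite type over $\Z$, and so they have a geometrically integral limit.
\end{enumerate}

\subsection{Trace maps}

Let $k$ be algebraically closed of characteristic $p$, and let $x_1,\dots,x_N$ be a separating transcendence basis of $L/k$.
The letter $q$ always denotes a power of $p$.
The iterated Cartier operator on top forms is
\[
\Tr_q\Big(\sum_{\alpha\in\{0,\dots,q-1\}^N}f_\alpha^q\,x^\alpha\,dx\Big)=f_{(q-1)\one}\,dx,\qquad dx=dx_1\wedge\dots\wedge dx_N .
\]
It does not depend on $x$, and it preserves regular forms on smooth models.
If $\xi$ vanishes to order $l$ at a smooth point, then $\Tr_q\xi$ vanishes there to order at least $l/q-N$.

\begin{lem}[cf.~\cite{Har}]\label{hara}
In Subsection \ref{spread}, assume that the $K_i$ are algebraically closed.
Let $Y$ be a smooth projective $K$-variety and $P$ an ample $\Q$-divisor with SNC support.
Then the following holds for almost all $i$.
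For every effective divisor $D$ on $Y_i$ and every sufficiently large power $q$ of $p_i$, the map
\[
\Tr_q\colon H^0(Y_i,\omega_{Y_i}(\lceil qP_i\rceil-D))\longrightarrow H^0(Y_i,\omega_{Y_i}(\lceil P_i\rceil))
\]
is surjective.
\end{lem}

\begin{proof}
Put $d=\dim Y$ and $H^{a,b}(l)=H^b(Y_i,\Omega^a_{Y_i}(\log\Supp P_i)(-\lceil lP_i\rceil))$.
By \cite[Section 3]{Har} and Serre duality, the trace
\[
H^0(\omega_{Y_i}(\lceil p_ilP_i\rceil))\longrightarrow H^0(\omega_{Y_i}(\lceil lP_i\rceil))
\]
is surjective if $H^{a,b}(l)=0$ for $a+b=d-1$ and $H^{a,b}(p_il)=0$ for $a+b=d$, $a>0$.
The Akizuki--Nakano theorem for $\Q$-divisors \cite[Corollary 3.8]{Har} gives $H^{a,b}(1)=0$ for $a+b<d$ and almost all $i$.
Serre vanishing over $\Spec S$ gives an $l_0$ such that, for almost all $i$, we have $H^{a,b}(l)=0$ whenever $b<d$ and $l\ge l_0$.
Since $p_i\ge l_0$ for almost all $i$, the case $D=0$ follows for every $q$.

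Now fix such an $i$, and fix $D$.
A klt SNC pair is strongly $F$-regular.
So there is a $q_0$ such that $\Tr_{q_0}$ maps the sheaf $\omega_{Y_i}(\lceil q_0lP_i\rceil-D)$ onto $\omega_{Y_i}(\lceil lP_i\rceil)$ for all $l$.
Here we use that there are only finitely many such maps, up to twisting by Cartier multiples of $P_i$.
By Serre vanishing they are surjective on global sections for $l\gg0$.
Take $l=q/q_0$.
\end{proof}

\section{Graded linear series in characteristic zero}\label{sec3}

In this section we prove Theorem \ref{C}.
Until its proof, $W$ is a smooth projective variety of dimension $d\ge1$ over an algebraically closed field $K$ of characteristic zero.

\subsection{Initial forms}

Let $E$ be a divisor over $W$, with uniformizer $\varpi$.
Let $H$ be an effective very ample divisor which does not contain the center of $E$.
For $f\in K(W)^\times$ with $a=\ord_Ef$, put
\[
\ini(f)=(f/\varpi^{a})|_E\cdot\tau^{a}\ \in\ \overline L:=K(E)(\tau).
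\]
Let $S_j=H^0(W,jH)$, and let $\overline S_j\subseteq\overline L$ be spanned by the initial forms of the elements of $S_j$.
Then $\dim\overline S_j=\dim S_j$, $1\in\overline S_j$ and $\overline S_j\overline S_{j'}\subseteq\overline S_{j+j'}$.
For $j\gg0$ the space $\overline S_j$ generates the field $\overline L$.

For a divisorial valuation $u$ of $\overline L$, put $\chi_j(u)=u(\overline S_j)/j\le0$.
This number can only decrease when $j$ is replaced by a multiple.
For an integer $b>0$, let $\sA_b$ consist of $0$ and the top forms $\xi$ of $\overline L$ for which there is a $j$ with $A_\xi(u)>b\chi_j(u)$ for all $u$.
This is a vector space.

\begin{lem}\label{upper}
We have $\dim\sA_b\le h^0(W,K_W+bH)$.
\end{lem}

\begin{proof}
It suffices to treat the forms which satisfy the inequality for a fixed $j$.
The valuation $\sum f_lt^l\mapsto\min(\ord_Ef_l+l)$ defines a divisor $\widetilde E$ over $W\times\mathbb A^1$, lying over $t=0$.
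Its function field is $\overline L$, and $\ini(f)$ is the restriction of $\widetilde f=ft^{-\ord_Ef}$ to $\widetilde E$.
Choose a basis $(f_l)$ of $S_j$ whose initial forms are a basis of $\overline S_j$.
Let $\mathcal Y\to W\times\mathbb A^1$ be a projective resolution which contains $\widetilde E$ and on which the span of the $\widetilde f_l$ is free with divisor $M$.
Then $\widetilde E\not\subseteq\Supp M$, and we may assume that $M+\widetilde E$ has SNC support.
The space $\overline S_j$ is free on $\widetilde E$ with divisor $M|_{\widetilde E}$.

The divisor $P=(b/j)M$ is nef and big over $\mathbb A^1$.
By Kawamata--Viehweg vanishing, the map
\[
H^0(\mathcal Y,K_{\mathcal Y}+\widetilde E+\lceil P\rceil)\longrightarrow H^0(\widetilde E,K_{\widetilde E}+\lceil P|_{\widetilde E}\rceil)
\]
is surjective.
The source is a free $K[t]$-module of rank $h^0(W,K_W+bH)$.
The target is killed by $t$, and it contains our forms by Lemma \ref{round}.
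\end{proof}

\begin{lem}\label{nonzero}
Let $\lambda>0$ be an integer, $Q\in|K_W+\lambda H|$ and $0\le\Delta\sim_\Q\lambda H$.
If $(W,\Delta-Q)$ is sub-lc and $E$ is its only lc place, then $\sA_{\lambda+1}\ne0$.
\end{lem}

\begin{proof}
Write $Q=\Div\eta+\lambda H$ and $\Delta=(\lambda/j)\Div f+\lambda H$ with $f\in S_j$.
On a log resolution, the $j$-canonical form $\eta^j/f^\lambda$ has divisor $-j(E+\Gamma)$, where the coefficients of $\Gamma$ are less than one.
Put $a=A_\eta(E)=A_W(E)+\ord_EQ>0$.
Let $\xi=\tau^a\dlog\tau\wedge\operatorname{Res}_E(\eta/\varpi^a)$.
The divisor of $\xi^j/\ini(f)^\lambda$ on $E\times\PP^1$ is
\[
-j\big(\Gamma|_E\times\PP^1+E\times\{0\}+E\times\{\infty\}\big).
\]
Hence $A_\xi(u)\ge(\lambda/j)\,u(\ini f)\ge\lambda\chi_j(u)\ge(\lambda+1)\chi_j(u)$.
The first inequality is strict unless $u$ comes from $E\times\{0\}$ or $E\times\{\infty\}$.
For $E\times\{0\}$ we have $A_\xi=a>0\ge(\lambda+1)\chi_j$.
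For $E\times\{\infty\}$ we have $\chi_j\le-a/\lambda<0$, so the last inequality is strict.
Thus $\xi\in\sA_{\lambda+1}$.
\end{proof}

\begin{prop}\label{toroidal}
Given $W$, $|H|$ and $\lambda$, there is an integer $j_0$ with the following property.
For every $E$ as in Lemma \ref{nonzero} there is a $G\in|j_0H|$ such that $E$ is an lc place of $(W',\Sigma)$ whenever $W'\to W$ is a resolution and $\Sigma$ is a reduced SNC divisor containing the preimage of $G$.
\end{prop}

\begin{proof}
We show that there are $f_1,\dots,f_d\in S_j$ with algebraically independent initial forms, where $j$ does not depend on $E$.
This suffices.
Indeed, $\bigwedge\dlog\ini(f_l)\neq0$ means that $\zeta=\bigwedge\dlog f_l$ has a non-zero residue along $E$.
If $\Sigma$ contains the divisors of the $f_l$, then $0=A_\zeta(E)\ge A_{W',\Sigma}(E)\ge0$.

Some $f_1\in S_1$ has a non-constant initial form.
Suppose that $f_1,\dots,f_r\in S_j$ have algebraically independent initial forms, where $1\le r<d$.
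Put
\[
b=\lambda+2+rj,\qquad h=h^0(W,K_W+bH).
\]
Since $r<d$, we can choose $j'\ge j$, independently of $E$, with
\begin{equation}\label{count0}
\dim S_{j'}>\binom{(h+r)j'+r}{r}.
\end{equation}
We claim that some element of $S_{j'}$ has an initial form transcendental over the field $K(\ini f_1,\dots,\ini f_r)$.
The proposition then follows by induction on $r$.

Assume the contrary.
Then $\overline S_{j'}$ generates a subfield of transcendence degree $r$.
Let $Y\to Z$ be a smooth morphism from a model of $\overline L$ to a smooth model of this subfield.
By Lemma \ref{nonzero} there are a form $\xi\ne0$ and an integer $j''$ with $A_\xi>(\lambda+1)\chi_{j''}$.
We may assume that $\overline S_{j''}$ generates $\overline L$.

Take a general point $z\in Z$, and let $u_0$ be the order of vanishing along a component of the fiber $Y_z$.
Then $\chi_j(u_0)=\chi_{j''}(u_0)=0$.
We have $\dim\sA_b\le h$ by Lemma \ref{upper}.
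As the characteristic is zero, no non-zero element of $\sA_b$ vanishes to order $h$ or more at a general point of $Y$.
The fiber has codimension $r$, so
\begin{equation}\label{wronski}
A_{\xi'}(u_0)<h+r\qquad\text{for all }0\ne\xi'\in\sA_b .
\end{equation}
By \eqref{count0} there is a non-zero $g\in\overline S_{j'}$ vanishing to order at least $(h+r)j'$ at $z$.

Let $Y'$ be a smooth projective model of $\overline L$ on which $\overline S_{j''}$ and $\langle1,\ini f_1,\dots,\ini f_r\rangle$ are free, with divisors $M$ and $M'$.
We may assume that $M$, $M'$ and $\Div g$ are supported on one SNC divisor.
The second space defines a morphism $Y'\to\PP^r$.
The divisor
\[
P=\frac{\lambda+1}{j''}M-\frac1{j'}\Div g
\]
is nef and big.
Since $g$ is algebraic over $K(\PP^r)$, no component of $\Div g$ dominates $\PP^r$.
Hence $\xi$ is a section of $\omega_{Y'}(\lceil P\rceil)$ over the generic point of $\PP^r$, and $h^0(K_{Y'}+\lceil P\rceil+lM')>0$ for $l\gg0$.
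By Kawamata--Viehweg vanishing, for $l\ge0$ this number is a polynomial in $l$ of degree at most $r$.
It is therefore positive for some $l\le r$, and hence for $l=r$.
By Lemma \ref{round} we get a form $\xi'\ne0$ with
\[
A_{\xi'}(u)>(\lambda+1)\chi_{j''}(u)+\frac{u(g)}{j'}+rj\,\chi_j(u)\qquad\text{for all }u.
\]
Since $u(g)/j'\ge\chi_{j'}(u)$, we have $\xi'\in\sA_b$.
But $A_{\xi'}(u_0)>h+r$, which contradicts \eqref{wronski}.
\end{proof}

\subsection{Passing to a finite level}

\begin{thm}[Theorem \ref{C}]\label{finite level}
Let $W$, $\eta$, $\gamma$ and $(V_e)$ be as in Theorem \ref{C}.
Put $\Phi_e(w)=A_\eta(w)-\frac\gamma e w(V_e)$ and $\Phi=\sup_e\Phi_e$.
If $\Phi(\ord_E)\ge\epsilon>0$ for all $E$, then $\Phi_e>0$ for every sufficiently divisible $e$.
\end{thm}

\begin{proof}
Algebraic extensions of the ground field are unramified, so we may assume that it is algebraically closed.
We may also assume $d=\dim W\ge1$.

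\textbf{Step 1.}
We show that $\Phi_e$ approximates $\Phi$ uniformly.
Choose an effective divisor $H_0$ such that $V_e\subseteq H^0(W,eH_0)$ for all $e$, the divisor $H:=\gamma H_0$ is integral and very ample, and $Q:=\Div\eta+H\ge0$.
Let $\ba_e$ be the base ideal of $V_e\subseteq H^0(W,eH_0)$.
Then
\[
\Phi_e(w)=A_W(w)+w(Q)-\frac{\gamma}{e}w(\ba_e).
\]
Fix an integer $l>0$.
For sufficiently divisible $e$, the asymptotic multiplier ideal $\mathcal J=\mathcal J(l\cdot\ba_\bullet)$ equals $\mathcal J(\ba_e^{l/e})$, so $w(\mathcal J)\ge\frac le w(\ba_e)-A_W(w)$.
Subadditivity gives $\ba_{ll'}\subseteq\mathcal J^{l'}$ for all $l'$ (see \cite[Sections 11.1 and 11.2]{Laz}).
Hence
\begin{equation}\label{uniform}
\Phi\le\Phi_e+\frac\gamma l A_W .
\end{equation}
We prove that $\Phi_e>0$ for such $e$ if $l$ is large.
Suppose not.
Below, $C$ denotes constants independent of $l$ and $e$.

\textbf{Step 2.}
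We find a toroidal divisor $E$ with $\Phi_e(\ord_E)\le0$.
Let $c\le1$ be the largest number such that $A_W(w)+w(Q)\ge\frac{c\gamma}{e}w(\ba_e)$ for all $w$.
Let $\Delta_0\sim_\Q cH$ be $c\gamma/e$ times the average of many general members of $|V_e|$.
Then $(W,\Delta_0-Q)$ is sub-lc and has lc places, and $\Phi_e\le0$ on each of them.

We now break ties in the usual way.
On a log resolution $\pi$, write $\pi^*H\sim_\Q A+G_0$, where $A$ is a general ample $\Q$-divisor and $G_0\ge0$ has general positive coefficients along the components of coefficient one.
For suitable small $\delta,\delta'>0$, replacing $\Delta_0$ by $(1-\delta)\Delta_0+\delta'\pi_*(A+G_0)$ leaves exactly one of the old lc places, say $E$.
Add a general effective $\Q$-divisor to reach the class $2H$, and add a general member of $|H|$ to $Q$.
Then Proposition \ref{toroidal} applies with $\lambda=2$.

By Noetherian induction on $|j_0H|$, we can take the pair $(W',\Sigma)$ in that proposition from finitely many families, with $\Sigma$ containing $\Supp\Div\eta$ and the exceptional divisors.
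So we may assume that $|A_\eta|$ and $A_W$ are at most $C$ on the components of $\Sigma$.
We may also choose a very ample $H'$ on $W'$ such that the pullback of $H_0$ has $H'$-degree at most $C$, and $H'-\Sigma_a$ is free for each component $\Sigma_a$.

As $E$ is an lc place of $(W',\Sigma)$, its center is a component of an intersection $\Sigma_1\cap\dots\cap\Sigma_r$.
For $b\in\Q^r_{\ge0}$, let $v_b$ be the monomial valuation with weights $b$ at this stratum.
Then $\ord_E=v_{b_0}$ for some $b_0\in\Z^r_{>0}$.

\textbf{Step 3.}
We claim that, for the maximum norm,
\begin{equation}\label{lip}
|\Phi_e(v_b)-\Phi_e(v_{b'})|\le C|b-b'|,\qquad A_W(v_b)\le C|b|
\end{equation}
(cf.~\cite{BFJ}).
The functions $A_\eta(v_b)$ and $A_W(v_b)$ are linear with bounded coefficients.
The zeros and poles on $W'$ of an element of $V_e$ have degree at most $Ce$.
So it suffices to show that, for a prime divisor $G\subseteq W'$, the function $v_b(G)$ is $(\deg G)$-Lipschitz in each coordinate of $b$.

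Take a closed point $x$ of the stratum.
If $x\notin G$, then $v_b(G)=0$ for all $b$.
Otherwise choose regular parameters $z_1,\dots,z_d$ at $x$ such that $z_1,\dots,z_r$ define $\Sigma_1,\dots,\Sigma_r$, and all $z_a$ are quotients of sections of $H'$ by one section not vanishing at $x$.
The image of $G$ under $z$ is a hypersurface of degree at most $\deg G$.
Its equation factors near $x$ as $P(z)=gg'$, where $g$ defines $G$.
The function $v_b(P(z))$ is a minimum of linear forms with coefficients in $[0,\deg G]$.
Both $v_b(g)$ and $v_b(g')$ are non-decreasing in each coordinate of $b$.
This proves the claim.

\textbf{Step 4.}
Let $T\ge2$ be an integer.
By Dirichlet's theorem there are an integer $1\le a\le T^d$ and $b\in\Z^r$ with $\big|b-ab_0/|b_0|\big|\le1/T$.
Then $b\in\N^r\setminus\{0\}$ and $|b|\le T^d$.
The valuation $v_b$ is a positive integral multiple of some $\ord_{E'}$.
By \eqref{uniform} and \eqref{lip},
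\[
\epsilon\le\Phi(v_b)\le\frac CT+\frac{\gamma CT^d}{l}.
\]
This is false if we take first $T$ and then $l$ large.
\end{proof}

\section{Fibrations of the anti-canonical cone}\label{sec4}

In this section we construct the fibration described in the introduction.

\begin{setting}\label{cone}
Let $X$ be a normal projective $n$-fold over an algebraically closed field $k$ of characteristic $p>0$, with $-K_X$ big.
Write $K_X=\Div\omega$ for a top form $\omega$, and put
\[
N=n+1,\quad L=k(X)(t),\quad R=\bigoplus_{j\ge0}H^0(X,-jK_X)\,t^j,\quad\Omega=\omega\wedge dt .
\]
We write $\deg$ for the degree in $t$, $R_j$ for the graded pieces, and $R_{\le a}$ for the space of elements of degree at most $a\in\R$.
The fraction field of $R$ is $L$.
The ring $R$ consists of the regular functions on the total space $\mathcal C$ of the canonical bundle of the smooth locus of $X$, and $\Omega$ generates $\omega_{\mathcal C}$.
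Define $\kappa_q$ by $\Tr_q(f\Omega)=\kappa_q(f)\Omega$.
Since $\Omega=t\,\omega\wedge\dlog t$, for $f\in R$ we have
\begin{equation}\label{kappa}
\kappa_q(f)\in R,\qquad \deg\kappa_q(f)+1\le(\deg f+1)/q .
\end{equation}

Let $m\ge1$ be the least integer such that $R_{\le m}$ contains a separating transcendence basis $x_1,\dots,x_N$ of $L/k$.
Write $dx=J\Omega$, so that $0\neq J\in R_{\le Nm-1}$.
Put $R^\flat=R_{\le(N+1)m}$.
We fix a dense affine open subset $U\subseteq\mathcal C$ such that $\sO(U)$ is a localization of $R$ in which $J$ is invertible.
For a divisorial valuation $w$ of $L/k$, put
\[
\theta(w)=\sup\{-w(f)/\deg f\mid f\in R\setminus k\}.
\]
Comparing $f$ with $1+f$ shows that $\theta(w)\ge0$.
\end{setting}

\subsection{Frobenius decomposition and log discrepancies}

\begin{lem}\label{roots}
Every $f\in R_{\le qa}$ can be written as
\[
J^qf=\sum_{\alpha\in\{0,\dots,q-1\}^N}x^\alpha g_\alpha^q\qquad\text{with }g_\alpha\in R_{\le a+Nm}.
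\]
We have $\mult_yg_\alpha\ge(\mult_yf)/q-N$ at every closed point $y\in U$.
\end{lem}

\begin{proof}
Write $f=\sum x^\alpha f_\alpha^q$.
Then $g_\alpha=Jf_\alpha=\kappa_q(x^{(q-1)\one-\alpha}Jf)$.
Apply \eqref{kappa} and the bound for the order of a trace.
\end{proof}

Taking $a=m$ and $q\gg0$, we see that $R^\flat$ generates the field $L$.
Next let $e>0$, apply the lemma to $f^{\lfloor qem/\deg f\rfloor}$ with $a=em$, and let $q\to\infty$.
This gives
\begin{equation}\label{theta}
em\,\theta(w)\le w(J)-Nw(R_{\le m})-w(R_{\le(e+N)m}).
\end{equation}

\begin{lem}\label{elc}
Let $0<\epsilon\le1/2$.
Suppose that $(X,B)$ is $\epsilon$-lc for some $B\ge0$ with $-(K_X+B)$ nef.
Then $A_\Omega(E)+\frac32\theta(\ord_E)\ge\epsilon$ for every divisor $E$ over $\mathcal C$.
\end{lem}

\begin{proof}
Let $w=\ord_E$, and let $v$ be its restriction to $k(X)$.
If $v$ is trivial, then $E$ is a closed point of $\PP^1_{k(X)}$.
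Either $A_\Omega(E)=1$, or $E$ is the point at infinity, where $A_\Omega=-1$ and $\theta=1$.

Otherwise $v$ is a positive integral multiple of $\ord_{E'}$, for a prime divisor $E'$ on a smooth model $X'$ of $k(X)$ (not necessarily proper).
The pair $(X'\times\PP^1,E'\times\PP^1+X'\times\{0,\infty\})$ is lc over the generic point of $E'$.
Hence $A_\Omega(w)\ge A_\omega(v)+w(t)$.
If $0\ne ft^j\in R_j$ and $D=\frac1j\Div f-K_X$, it follows that
\[
A_\Omega(w)+\theta(w)\ge A_\omega(v)-v(f)/j=A_{X,D}(v).
\]
So it suffices to show that $\sup_DA_{X,D}(v)\ge A_{X,B}(v)$, where $0\le D\sim_\Q-K_X$.

Choose $G\ge0$ with $-(K_X+G)$ ample, and put $B_\delta=(1-\delta)B+\delta G$ for small $\delta>0$.
Then $-(K_X+B_\delta)$ is ample.
Adding an effective $\R$-Cartier divisor which does not contain the center of $v$, we get $0\le D\sim_\R-K_X$ with $A_{X,D}(v)=A_{X,B_\delta}(v)$.
The divisors with the same support which are $\R$-linearly equivalent to $-K_X$ form an open subset of a rational affine space, so we can approximate $D$ by $\Q$-divisors.
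Now let $\delta\to0$.
\end{proof}

\subsection{Base loci at a generic point}

Let $\kk\supseteq k$ be an algebraically closed field of infinite transcendence degree over $k$.
A subscript $\kk$ denotes base change.
Lemma \ref{roots} and \eqref{kappa} also hold for $R_\kk$.
A point $y\in U(\kk)$ is \emph{generic} if it lies over the generic point of $U$.
Any two generic points are conjugate under $\Aut(\kk/k)$.

For $y\in U(\kk)$ and an integer $s\ge1$, let $\bb_s(y)\subseteq\sO(U_\kk)$ be the ideal generated by $R^\flat_\kk\cap\m_y^s$, and let $B_s(y)$ be its zero set.
For generic $y$ we put
\[
d(s)=\dim_yB_s(y),\qquad r(s)=\dim R^\flat_\kk/(R^\flat_\kk\cap\m_y^s)\le s^N .
\]
These numbers do not depend on $y$, and $d(s)$ is non-decreasing.

\begin{lem}\label{propagate}
Let $y'\in B_s(y)$ and $0\ne f\in R^\flat_\kk$.
If $\mu=\mult_yf>(N+1)(s+N)$, then $\mult_{y'}f\ge\mu/(s+N)$.
\end{lem}

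\begin{proof}
Put $a=\lceil q(s+N)/\mu\rceil$.
For $q\gg0$ we have $\deg f^a\le qm$ and $\mult_yf^a\ge q(s+N)$.
Lemma \ref{roots} gives $f^a\in\bb_s(y)^q$.
Thus $a\mult_{y'}f\ge q$, and we let $q\to\infty$.
\end{proof}

Put $C_N=N!\,(3N+3)^N$.

\begin{lem}\label{count}
Let $y$ be generic, and let $F$ be a $d$-dimensional irreducible component of $B_s(y)$.
Let $\sO$ be the local ring of $U_\kk$ along $F$, and let $\ell$ be the length of $\sO/\bb_s(y)\sO$.
If $u_1,\dots,u_d\in R^\flat_\kk$ restrict to a transcendence basis of $\kk(F)$, then
\[
\ell\cdot[\kk(F):\kk(u)]\le C_N\,r(s).
\]
\end{lem}

\begin{proof}
Put $c=N-d$.
General elements $b_1,\dots,b_c\in R^\flat_\kk\cap\m_y^s$ form a regular sequence in $\sO$ and generate a reduction $I$ of $\bb_s(y)\sO$.
The algebra $\sO/I$ has finite dimension $\rho\ge\ell\,[\kk(F):\kk(u)]$ over $\kk(u)$.
Since $\sO$ is a localization of $R_\kk$, this algebra has a basis $f_1,\dots,f_\rho\in R_\kk$.

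Let $q\gg0$ and $a=\l\!\lfloor q/(3N+3)\rfloor$.
The elements $f_lb^\beta u^{\beta'}$ with exponents of total degrees $|\beta|,|\beta'|\le a$ have degree at most $qm$.
There are at least $\rho a^N/N!$ of them.
They are linearly independent over $\kk$ modulo $I^{a+1}$, because $\operatorname{gr}_I\sO$ is a polynomial ring over $\sO/I$.
As $\bb_s(y)^q\sO\subseteq I^{a+1}$ for $q\gg0$, they are also independent modulo $\bb_s(y)^q$.

On the other hand, consider the map $f\mapsto(g_\alpha\bmod\m_y^s)_\alpha$ given by Lemma \ref{roots} on $(R_\kk)_{\le qm}$.
It is semilinear, its target has dimension $q^Nr(s)$, and its kernel lies in $\bb_s(y)^q$.
So $\rho a^N/N!\le q^Nr(s)$, and we let $q\to\infty$.
\end{proof}

\begin{prop}\label{fibration}
Let $s\ge N+2$.
Assume that $d(s)=d(s(s+N))=:d$ and $p>C_Ns^N$.
Let $y$ be generic, and identify $L$ with $k(y)\subseteq\kk$.
Then $B_s(y)$ has a unique irreducible component $F$ through $y$.
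It is defined over a field $k\subseteq K\subseteq L$, and $y$ is a generic point of $F$ over $K$.
In particular, $L/K$ is a regular extension of transcendence degree $d$, and $\kk(F)$ is the fraction field of $L\otimes_K\kk$.
\end{prop}

\begin{proof}
Put $s'=s(s+N)$, and let $F$ be a $d$-dimensional component of $B_s(y)$ through $y$.
It is also a component of $B_{s'}(y)$.
Let $y'\in F$ be generic over the algebraic closure of $k(y)$.
It specializes to $y$, so it is a generic point of $U$.
Lemma \ref{propagate} gives $B_s(y')\subseteq B_{s'}(y)$, and the latter set coincides with $F$ near $y'$.
Since $\dim_{y'}B_s(y')=d$, the variety $F$ is the only component of $B_s(y')$ through $y'$.
By conjugation, $B_s(y'')$ has a unique component $F_{y''}$ through $y''$ for every generic point $y''$.
In particular $F_y=F=F_{y'}$.

The ideal $\bb_s(y)$ is defined over $k(y)$.
By uniqueness, $F$ is the reduction of $(F_0)_\kk$ for a $k(y)$-variety $F_0$ contained in the subscheme defined by $\bb_s(y)$.
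The multiplicity of $(F_0)_\kk$ along $F$ is a power of $p$.
By Lemma \ref{count} it is at most $\ell\le C_Ns^N<p$, so it is one.
Thus $F$ is defined over $k(y)$.

Let $K\supseteq k$ be the smallest field of definition of $F$.
Take $\sigma\in\Aut(\kk/k)$ with $\sigma(y')=y$.
Then $\sigma(F)=\sigma(F_{y'})=F_y=F$, so $\sigma$ fixes $K$ pointwise.
Since $y'$ is generic on $F$ over $K$, so is $y$.
\end{proof}

\subsection{Leading terms along the fiber}\label{leading}

We keep the notation of Proposition \ref{fibration} and put $c=N-d$.
For a real number $e>0$, let
\[
V_e=K\cdot R_{\le em}\subseteq L .
\]
The image of $(R_\kk)_{\le em}$ in $\kk(F)$ is $V_e\otimes_K\kk$.

Choose a separating transcendence basis $z_1,\dots,z_c$ of $K/k$, and write $\Omega=dz\wedge\eta$, where $\eta$ is a top form of $L/K$.
The functions $\zeta_l=z_l-z_l(y)$ are regular parameters of the local ring $\sO$ of $U_\kk$ along $F$.
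We order the monomials $\zeta^\alpha$ first by degree and then lexicographically.
For $0\ne f\in\sO$, we write the smallest term of $f$ as
\[
\lead(f)\,\zeta^{\nu(f)},\qquad\lead(f)\in\kk(F)^\times,\quad\nu(f)\in\N^c .
\]
Identify $\widehat\sO$ with $\kk(F)[[\zeta]]$ by means of a separating transcendence basis of $L/K$.
The trace is then computed term by term.
Hence, if $\nu(f)=q\alpha-\one$ and $\Tr_q(\lead(f)\eta)=h\eta\ne0$ on $F$, we have
\begin{equation}\label{leadtrace}
\nu(\kappa_q(f))=\alpha-\one,\qquad\lead(\kappa_q(f))=h .
\end{equation}

\begin{lem}\label{exponents}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $0\ne f\in(R_\kk)_{\le em}$, then $\lead(f)\in V_e\otimes_K\kk$.
\item Let $s_1>(N+1)(s+N)$ satisfy $d(s_1)=d$.
Then the number of $\alpha\in\nu(R^\flat_\kk\setminus\{0\})$ of total degree less than $s_1$ is at least
\[
\frac{s_1^c}{c!\,(s+N)^c\,C_N\dim_KV_{N+1}} .
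\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(h_l)$ be a $K$-basis of $V_e$.
Then $f=\sum a_lh_l$ with $a_l\in K\otimes_k\kk\subseteq\kk[[\zeta]]$, and the restrictions $h_l|_F$ are linearly independent over $\kk$.
The assertion follows.

(2) The variety $F$ is a component of $B_{s_1}(y)$.
By Lemma \ref{propagate}, the ideal $\bb_{s_1}(y)$ has order at least $s_1/(s+N)$ along $F$.
So Lemma \ref{count} gives $C_Nr(s_1)\ge(s_1/(s+N))^c/c!$.
An element of order at least $s_1$ along $F$ lies in $\m_y^{s_1}$.
Hence $r(s_1)$ is at most the dimension of $R^\flat_\kk$ modulo such elements.
By (1), each exponent contributes at most $\dim_KV_{N+1}$ to this dimension.
\end{proof}

\section{Birational boundedness of the cones}\label{sec5}

In this section we show that, in large characteristic, the base of the fibration is a point.

\begin{setting}\label{sequence}
Fix $n$ and $0<\epsilon\le1/2$.
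Let $(X_i,B_i)$ be $n$-dimensional pairs satisfying (i) and (ii) of Theorem \ref{A}, over algebraically closed fields $k_i$ of characteristic $p_i\to\infty$.
We use the notation of Section \ref{sec4} with a subscript $i$.
\end{setting}

\subsection{The limit of the generic fibers}

For each $s$, the number $d_i(s)\in\{0,\dots,N\}$ takes the same value for almost all $i$.
Fix $s\ge N+2$ for which this value, say $d$, is maximal, and put $c=N-d$.
Proposition \ref{fibration} applies for almost all $i$ and gives fields $k_i\subseteq K_i\subseteq\kk_i$.
Let $k\subseteq K\subseteq\kk$ be their ultraproducts.

The space $V_{N+1,i}$ contains $1$ and generates $L_i$.
It therefore defines a geometrically integral non-degenerate projective $K_i$-variety with function field $L_i$.
By Lemma \ref{count}, applied to general $u_1,\dots,u_d$, the degree of this variety is at most $C_Ns^N$.
The dimension of its ambient space is then bounded too.
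So these varieties have a limit over $K$.
Let $L$ be its function field, $V_{N+1}\subseteq L$ the limit of the $V_{N+1,i}$, and $J\in V_{N+1}$ the limit of the $J_i$.

Let $W$ be a smooth projective model of $L/K$ on which $V_{N+1}$ is free with divisor $M$.
Choose an effective divisor $H\ge\Div J+(N+1)M$.
For almost all $i$, the inequality \eqref{theta} with $e=1$ gives
\begin{equation}\label{poles}
m_i\theta_i(w)\le w(H_i)\qquad\text{for all divisorial valuations $w$ of }L_i/K_i .
\end{equation}
Hence $V_{e,i}\subseteq H^0(W_i,\lfloor eH_i\rfloor)$ for all $e>0$.
These spaces have limits $V_e\subseteq H^0(W,\lfloor eH\rfloor)$, and $V_eV_{e'}\subseteq V_{e+e'}$.

For a prime divisor $E$ on a smooth model of $L_i/K_i$ we have $A_{\eta_i}(E)=A_{\Omega_i}(E)$.
So Lemma \ref{elc} and \eqref{poles} show that $\eta_i\in H^0(W_i,\omega_{W_i}(2H_i))$.
Thus the $\eta_i$ have a limit $\eta\ne0$.

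Either $m_i$ equals a constant $m$ for almost all $i$, or $m_i\to\infty$ along the ultrafilter.
We put $\gamma=3/(2m)$ in the first case and $\gamma=0$ in the second.

\begin{lem}\label{limit elc}
For every divisor $E$ over $W$ we have
\[
\sup_{e\in\Z_{>0}}\Big(A_\eta(E)-\frac\gamma e\ord_E(V_e)\Big)\ge\epsilon .
\]
\end{lem}

\begin{proof}
Realize $E$ on a smooth model, and fix $e$.
Apply Lemma \ref{elc} and \eqref{theta} to a component of $E_i$, and pass to the limit in $i$.
With $w=\ord_E$ we obtain
\[
\epsilon\le A_\eta(E)+\frac\gamma e\big(w(J)-Nw(V_1)-w(V_{e+N})\big).
\]
Now let $e\to\infty$.
\end{proof}

\subsection{Extension from the fiber}

\begin{prop}\label{extension}
Let $e\ge N+1$ and $b>0$ be rational numbers, and let $h\in L^\times$.
Assume that
\[
A_{h\eta}(w)>\frac be\,w(V_e)\qquad\text{for all divisorial valuations $w$ of }L/K.
\]
Then for every $\delta>0$ there is an $\alpha\in\N^c$ with the following property.
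For almost all $i$ and every $\beta\in\{0,1\}^c$, there is a non-zero $f\in R_i\otimes\kk_i$ such that
\[
\deg f\le(b+\delta)m_i-1,\qquad\nu(f)=\alpha+\beta,\qquad\lead(f)=h_i .
\]
\end{prop}

\begin{proof}
\textbf{Step 1.}
We choose $\alpha$.
Take a smooth projective model $W'$ on which $V_e$ is free, and on which its divisor and $\Div(h\eta)$ are supported on one SNC divisor.
The hypothesis says that a certain SNC divisor on $W'$ has coefficients less than one.
So $A_{h\eta}(w)-\frac be w(V_e)$ is at least a fixed positive multiple of $A_{W'}(w)$, also after base change to $\kk$.
By \eqref{izumi} there is a $0<\delta_1<\delta/(N+1)$ such that
\begin{equation}\label{margin}
A_{h\eta}(w)>\frac be\,w(V_e)+\sum_l\lambda_l\,w(g_l)
\end{equation}
for all divisorial $w$ over $W'_\kk$, all non-zero $g_l\in V_{N+1}\otimes_K\kk$, and all $\lambda_l\ge0$ with $\sum\lambda_l\le\delta_1$.

For a given large $s_1$, the set of exponents in Lemma \ref{exponents} (2) is the same set $S\subseteq\N^c$ for almost all $i$.
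It contains $0$, and $\#S\ge c_0s_1^c$ with $c_0>0$ independent of $s_1$.
Suppose $c>0$.
If the convex hull of $S$ contains no ball of radius $\varrho$, then it lies between two parallel hyperplanes at distance $O(\varrho)$, and $\#S=O((\varrho+1)s_1^{c-1})$.
So for $s_1\gg0$ the set $\delta_1\cdot\operatorname{conv}(S)$ contains $\alpha+\one+\{0,1\}^c$ for some $\alpha\in\N^c$.
For $c=0$ this is trivial.

Fix $\beta$, and write
\[
\alpha':=\alpha+\one+\beta=\sum_l\lambda_l\alpha_l,\qquad\alpha_l\in S,\quad\lambda_l\in\Q_{>0},\quad\sum_l\lambda_l\le\delta_1 .
\]
Choose $b_{l,i}\in R_i^\flat\otimes\kk_i$ with $\nu(b_{l,i})=\alpha_l$.
By Lemma \ref{exponents} (1), the functions $\lead(b_{l,i})$ have a non-zero limit $g_l\in V_{N+1}\otimes_K\kk$.

\textbf{Step 2.}
We express $h\eta$ as a trace on the fiber.
Let $Y\to W'_\kk$ be a projective resolution, let $M\ge0$ now denote the divisor of $V_e$ on $Y$, and put
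\[
P=\frac beM-\sum_l\lambda_l\Div g_l .
\]
This divisor is nef and big.
We may choose $Y$ and $G\ge0$ so that $P$ and $G$ are supported on one SNC divisor and $P'=P-\delta'G$ is ample for all small $\delta'>0$.
Fix a rational $\delta'$ with $\lceil P'\rceil=\lceil P\rceil$.
By \eqref{margin} and Lemma \ref{round}, $h\eta\in H^0(Y,\omega_Y(\lceil P'\rceil))$.

Now fix an index $i$ for which Lemma \ref{hara} holds for $(Y,P')$, and drop it from the notation.
For every $D\ge0$ and $q\gg0$ there is a top form $\xi$ with
\[
\Tr_q\xi=h\eta,\qquad\Div\xi\ge D-\lceil qP\rceil .
\]

\textbf{Step 3.}
We extend $\xi$ to the cone.
Put $n_l=\lceil q\lambda_l\rceil-1$ and $a=\lceil qb/e\rceil$.
The vector
\[
\rho=q\alpha'-\one-\sum n_l\alpha_l=\sum(q\lambda_l-n_l)\alpha_l-\one
\]
lies in $\N^c$ and takes finitely many values as $q$ varies.
For each value fix $r_\rho\in R_\kk$ with $\nu(r_\rho)=\rho$.
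This is possible because $\sO$ is a localization of $R_\kk$.

The space $V_e$ defines a birational morphism on $Y$.
So the section ring of $M$ is finite and birational over the subring generated by $V_e$.
A non-zero homogeneous element $\sigma$ of the conductor, of degree $a_0$ say, satisfies
\[
\sigma\cdot H^0(Y,a'M)\subseteq V_{(a'+a_0)e}\otimes_K\kk\qquad\text{for all }a'\geq 0.
\]
If $D$ is large enough, independently of $q$, then
\[
\frac{\xi}{\sigma\,\lead(r_\rho)\prod_l g_l^{n_l}\cdot\eta}\in H^0(Y,aM).
\]
Hence there is an $f_0\in R_\kk$ of degree at most $(a+a_0)em$ such that $f_1=f_0\,r_\rho\prod b_l^{n_l}$ satisfies
\[
\nu(f_1)=q\alpha'-\one,\qquad\lead(f_1)\,\eta=\xi .
\]
As $q\to\infty$ we have $\deg f_1\le q(b+(N+1)\delta_1)m+O(1)$.
By \eqref{kappa} and \eqref{leadtrace}, the element $f=\kappa_q(f_1)$ has the required properties for $q\gg0$.
\end{proof}

\begin{thm}\label{bir bdd}
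In Setting \ref{sequence}, we have $m_i=m$ and $K_i=k_i$ for almost all $i$.
Moreover, there is an integer $e\ge N+1$ such that, for almost all $i$,
\begin{equation}\label{klt cone}
A_{\Omega_i}(w)>\frac{3}{2em}\,w\big((R_i)_{\le em}\big)\qquad\text{for all divisorial valuations $w$ of }L_i/k_i .
\end{equation}
\end{thm}

\begin{proof}
\textbf{Case 1.}
Suppose that $m_i\to\infty$ and $d=0$.
The hypothesis of Proposition \ref{extension} is then empty.
Take $h=1$ and $b=\delta=1/2$.
We get $f_0,\dots,f_N\in R_i\otimes\kk_i$ of degree at most $m_i-1$, with $\nu(f_0)=\alpha$ and with $\nu(f_l)-\alpha$ the $l$-th unit vector.
The matrix with rows $(f_l,\zeta_1\partial_1f_l,\dots,\zeta_N\partial_Nf_l)$ has non-zero determinant, as its smallest term shows.
So $N$ of the differentials $df_l$ are independent.
By multilinearity, $(R_i)_{\le m_i-1}$ contains a separating transcendence basis.
This contradicts the definition of $m_i$.

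\textbf{Case 2.}
Suppose that $m_i\to\infty$ and $d>0$.
Since $\gamma=0$, Lemma \ref{limit elc} shows that $\eta$ is regular on $W$.
By \eqref{izumi} there is a rational number $0<\mu<1$ with $\mu\,w(H)<A_W(w)\le A_\eta(w)$ for all $w$.
For rational $e\ge N+1$ and $0\ne h\in V_e$ we then have
\[
A_{h\eta}(w)>w(h)+\mu\,w(H)\ge\frac{e-\mu}{e}\,w(V_e).
\]
Apply Proposition \ref{extension} with $b=e-\mu$ and $\delta=\mu/2$.
By Lemma \ref{exponents} (1) we get $h\in V_{e-\mu/2}$.
Repeating this, we find $V_e\subseteq V_{N+1}$ for all $e$.
This is impossible, since $\bigcup_eV_e$ contains all powers of a non-constant function.

\textbf{Case 3.}
We are left with the case $m_i=m$, where $\gamma=3/(2m)$.
By Lemma \ref{limit elc} and Theorem \ref{finite level}, there is an integer $e\ge N+1$ with $A_\eta(w)>\frac\gamma e w(V_e)$ for all $w$.
Suppose that $c>0$.
Apply Proposition \ref{extension} with $h=1$, $b=\gamma$, $\delta=1/(4m)$ and $\beta\ne0$.
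We get a non-zero $f$ with $\deg f\le3/4$ and $\nu(f)\ne0$.
The first condition makes $f$ a constant, and the second makes it vanish on the fiber.
This is absurd.
So $c=0$, that is, $K_i=k_i$ and $\eta_i=\Omega_i$.
By Lemma \ref{round}, the inequality for $\eta$ can be tested on one log resolution.
Hence it specializes to \eqref{klt cone}.
\end{proof}

\section{Boundedness of log Fano varieties}\label{sec6}

In this section we pass from the cones to the varieties $X_i$ and prove Theorems \ref{A} and \ref{B}.
We keep the notation of Section \ref{sec5}, where now $K=k$.

\subsection{Complements}

\begin{prop}\label{complement}
There are a smooth projective $n$-fold $W_0$ over $k$ and a $\Q$-divisor $\Gamma=\Gamma^+-\Gamma^-$ with SNC support, written as the difference of its positive and negative parts, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $K_{W_0}+\Gamma\sim_\Q0$, the divisor $\Gamma^+$ is big, and $(W_0,\Gamma^+)$ is klt and terminal;
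\item for almost all $i$, the pair $(W_{0,i},\Gamma_i)$ is crepant birational to $(X_i,\Delta_i)$ for some $\Delta_i\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $e$ as in Theorem \ref{bir bdd}.
Put $a=em$, $j=(a^2+1)\,a!$ and $T_i=H^0(X_i,-jK_{X_i})$.

\textbf{Step 1.}
We show that, for almost all $i$, the space $T_i$ defines a birational map and
\begin{equation}\label{klt X}
A_{\omega_i}(v)>v(T_i)/j\qquad\text{for all divisorial valuations $v$ of }k_i(X_i).
\end{equation}
We omit $i$ in this step.
The space $R_{\le a}$ generates $k(X)(t)$.
So the degrees $l\le a$ with $R_l\ne0$ have greatest common divisor one, and there are non-zero elements $\sigma_1\in R_{a^2+1}$ and $\sigma_2\in R_{a^2}$.
The field $k(X)$ is generated by the elements $f\sigma_2^l/\sigma_1^l$ with $f\in R_l$ and $1\le l\le a$.
Each of them is a ratio of two elements of $R_{l(a^2+1)}$, and hence of $R_j$.
This proves birationality.

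Given $v$ and $\lambda\in\Q$, define a divisorial valuation by $w(\sum f_lt^l)=\min(v(f_l)+l\lambda)$.
Then $A_\Omega(w)=A_\omega(v)+\lambda$.
Choose $\lambda$ so that the minimum of $w(R_l)/l$, over the $1\le l\le a$ with $R_l\neq0$, is zero.
Then $w(R_{\le a})=0$ and $v(T)+j\lambda=w(R_j)\le0$.
So \eqref{klt cone} gives $A_\omega(v)>-\lambda\ge v(T)/j$.

\textbf{Step 2.}
We pass to the limit.
Choose $0\ne f_i\in T_i$, and put $\sigma_i=f_it^j$ and $\xi_i=\omega_i^{j}/f_i$.
Since $T_it^j\subseteq V_{j/m,i}$, the elements $\sigma_i$ have a limit in $L$, and the spaces $f_i^{-1}T_i$ have a limit $T\subseteq L$.
By Step 1, the models of $L_0=k(T)$ specialize to models of $k_i(X_i)$.

Let $u$ be a transcendence basis of $L_0$, and write $\xi_i=\varphi_i\,(du_i)^j$ with $\varphi_i\in k_i(X_i)$.
The identity
\[
\xi_i\wedge(\dlog\sigma_i)^j=j^j\,\Omega_i^j/\sigma_i
\]
shows that the $\varphi_i$ have a limit $\varphi\in L$.
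The extension $L_0\subseteq L_0(\varphi)$ specializes to a trivial one, so $\varphi\in L_0$.
Hence the $\xi_i$ have a limit $\xi$, which is a $j$-canonical form of $L_0$.
By \eqref{klt X} we have $A_\xi(v)>v(T)/j$ for all divisorial valuations $v$ of $L_0$.

\textbf{Step 3.}
Let $W_0$ be a smooth projective model of $L_0$ on which $T$ is free with divisor $M$, and on which $\Gamma_0=-(\Div\xi+M)/j$ has SNC support.
The coefficients of $\Gamma_0$ are at most $1-1/j$.
After further blow-ups, its components with positive coefficient are disjoint \cite[Proposition 2.36]{KM}.
For general $h_1,h_2\in T$, put
\[
\Gamma=\Gamma_0+\frac1{2j}\sum_{l=1}^2(\Div h_l+M)=-\frac1{2j}\Div\frac{\xi^2}{h_1h_2}.
\]
If two components of $\Gamma^+$ meet, the sum of their coefficients is less than one.
Since $M$ is big, (1) follows (see \cite[Corollary 2.31]{KM}).
On $X_i$, the same pluricanonical form defines the divisor
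\[
\Delta_i=\frac1{2j}\sum_{l=1}^2\big(\Div(f_ih_{l,i})-jK_{X_i}\big)\ge0 .
\]
This proves (2).
\end{proof}

\subsection{Boundedness}

Recall that a normal projective variety $Z$ is \emph{of Fano type} if there is a klt pair $(Z,\Delta)$ with $-(K_Z+\Delta)$ ample.

\begin{thm}\label{limit variety}
In Setting \ref{sequence}, there is a variety $Z$ of Fano type over $k$ such that $X_i\cong Z_i$ for almost all $i$.
\end{thm}

\begin{proof}
Let $(W_0,\Gamma)$ be as in Proposition \ref{complement}.
For almost all $i$, every exceptional divisor over $W_{0,i}$ has log discrepancy greater than one for $(W_{0,i},\Gamma_i)$.
So has every component of $\Gamma_i^-$.
The prime divisors of $X_i$ have log discrepancy at most one.
Hence they are divisors on $W_{0,i}$ which are not components of $\Gamma^-_i$.

\textbf{Step 1.}
We construct finitely many candidates for $Z$.
A function with poles only along $\Gamma_i^-$ has no poles on $X_i$, so it is constant.
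Therefore $K_{W_0}+\Gamma^+\sim_\Q\Gamma^-$ has Iitaka dimension zero.
By \cite{BCHM}, the pair $(W_0,\Gamma^+)$ has a good minimal model $Y$.
The map $W_0\dashrightarrow Y$ contracts exactly the components of $\Gamma^-$.
Thus $Y$ is $\Q$-factorial and of Fano type, and it is a Mori dream space by \cite[Corollary 1.3.2]{BCHM}.

By \cite[Proposition 1.11]{HK} there are only finitely many birational contractions $Y\dashrightarrow Z^{(l)}$ to normal projective varieties.
Each $Z^{(l)}$ is of Fano type, and its nef cone is generated by finitely many free divisors.
Let $\widehat W\to W_0$ be a projective resolution with morphisms $g\colon\widehat W\to Y$ and $\pi_l\colon\widehat W\to Z^{(l)}$.
Suppose that $D\in N^1(\widehat W)_\R$ and that $g_*D$ is pseudo-effective.
By the same proposition, for some $l$ we can write
\begin{equation}\label{chamber}
D\equiv\pi_l^*P+F_1-F_2 .
\end{equation}
Here $F_1\ge0$ is $\pi_l$-exceptional, $F_2\ge0$ is $g$-exceptional, and $P$ is nef.
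Moreover, $P$ is ample if $g_*D$ is big, and $(P^n)=0$ otherwise.

We spread out these varieties and morphisms, their exceptional divisors, the generators of the nef cones, dual bases of $N^1(\widehat W)_\Q$ and $N_1(\widehat W)_\Q$, and the $\Q$-linear equivalences which express all these divisors in the basis.
This is a finite amount of data.
So, for almost all $i$, all the decompositions \eqref{chamber} specialize at once, together with the stated properties.
Also, the first paragraph shows that $\widehat W_i\dashrightarrow X_i$ is a birational contraction which contracts all $g_i$-exceptional divisors.

\textbf{Step 2.}
We compare N\'eron--Severi groups.
The specialization map $N^1(\widehat W)_\R\to N^1(\widehat W_i)_\R$ is injective.
Since $Y$ is of Fano type, $H^2(\widehat W,\sO_{\widehat W})=0$, and so $\rho(\widehat W)=b_2(\widehat W)$.
Smooth and proper base change gives $\rho(\widehat W_i)\le b_2(\widehat W_i)=b_2(\widehat W)$.
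Hence the specialization map is bijective.

\textbf{Step 3.}
We identify $X_i$.
Let $A$ be an ample divisor on $X_i$.
Let $\phi\colon G\to\widehat W_i$ and $\psi\colon G\to X_i$ be the projections from the normalized graph.
The divisor $D_i=\phi_*\psi^*A$ is big.
By the negativity lemma, $\phi^*D_i=\psi^*A+F$ with $F\ge0$ exceptional for $\phi$, and hence for $\psi$.
Let $D\in N^1(\widehat W)_\R$ specialize to $D_i$.

We claim that $g_*D$ is big.
Otherwise there is a class $A'$ on $Y$, ample or zero, such that $g_*D+A'$ is pseudo-effective but not big.
Apply \eqref{chamber} to $D+g^*A'$ and specialize.
The left side is big on $\widehat W_i$, so $P_i$ is big.
But $P_i$ is nef with $(P_i^n)=0$.
This proves the claim.

Now \eqref{chamber} applies to $D$, with $P$ ample.
Writing $\psi'=\pi_{l,i}\circ\phi$, we get
\[
\psi^*A+(F+\phi^*F_{2,i})\equiv\psi'^*P_i+\phi^*F_{1,i}.
\]
The divisor $F+\phi^*F_{2,i}$ is effective and $\psi$-exceptional, and $\phi^*F_{1,i}$ is effective and $\psi'$-exceptional.
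The negativity lemma, applied to $\psi$ and to $\psi'$, shows that they are equal.
So $\psi^*A\equiv\psi'^*P_i$, and $\psi$ and $\psi'$ contract the same curves.
Therefore $X_i\cong Z^{(l)}_i$.
One value of $l$ occurs for almost all $i$.
\end{proof}

\begin{thm}[Theorem \ref{A}]\label{main}
Given $n$ and $\epsilon>0$, there are integers $p_0$ and $v$ with the following property.
Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $n$ over an algebraically closed field of characteristic $p>p_0$, with $B\ge0$, $-(K_X+B)$ nef and $-K_X$ big.
Then $X$ has a very ample divisor of degree at most $v$, lifts to the Witt vectors, admits a projective resolution, has rational singularities, and satisfies $H^l(X,\sO_X)=0$ for $l>0$.
\end{thm}

\begin{proof}
We may assume $\epsilon\le1/2$.
If the theorem is false, then for every $i$ there is a pair $(X_i,B_i)$ which violates it with $p_0=v=i$.
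By Theorem \ref{limit variety}, we have $X_i\cong Z_i$ for almost all $i$, where $Z$ is of Fano type in characteristic zero.
The variety $Z$ has a very ample divisor, a projective resolution and rational singularities, and $H^l(Z,\sO_Z)=0$ for $l>0$.
All of this spreads out over a finitely generated ring $S$.
We may take $S$ smooth over $\Z$ and the model of $Z$ flat over $S$.
Then $S\to k_i$ lifts to the Witt vectors of $k_i$.
So almost all $X_i$ satisfy the conclusion with one and the same $v$, which is a contradiction.
\end{proof}

\begin{cor}[Theorem \ref{B}]\label{index}
Fix $n$, $r$, $\delta>0$ and an algebraically closed field of characteristic $p>p_0(n,1/r)$.
The pairs $(X,\Delta)$ with $X$ a weak Fano $n$-fold, $rK_X$ Cartier, $K_X+\Delta\sim_\Q0$ and all non-zero coefficients of $\Delta$ at least $\delta$ form a bounded family.
\end{cor}

\begin{proof}
The log discrepancies of $X$ are positive multiples of $1/r$.
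So Theorem \ref{main} gives a very ample divisor $H$ with $(H^n)\le v$.
Adjunction on a general curve section gives
\[
\delta\,(H^{n-1}\cdot\Supp\Delta)\le(H^{n-1}\cdot(-K_X))\le(n-1)v+2 .
\]
The assertion now follows from \cite[Lemma 2.29]{Sat}.
\end{proof}

\end{document}
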